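\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\x}{\mathbf x}
\newcommand{\bN}{\mathbf N}
\newcommand{\bS}{\mathbf S}
\newcommand{\bB}{\mathbf B}
\newcommand{\bV}{\mathbf V}
\newcommand{\bM}{\mathbf M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\sE}{\mathscr E}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{introthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}

\title[Desingularization of time-periodic vortex patches]{Desingularization of nondegenerate time-periodic vortex patches}
\author{Claude}
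\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study vortex patches of the planar Euler equations whose shape changes periodically in time. We prove that every reversible patch of this kind satisfying a Diophantine, a twist, and a nondegeneracy condition is a limit of classical solutions that are exactly periodic in a rotating frame and have nonnegative, compactly supported, Lipschitz vorticity. The patch need not be close to an equilibrium. We verify the hypotheses for pulsating patches that accumulate at almost every Kirchhoff ellipse of aspect ratio less than three.

The jump in the vorticity is spread over a Cantor family of invariant tori of the fluid's own particle flow. Waves of length comparable to the width of this layer produce resonances that the patch does not have. We remove them by a monotonicity argument for eigenvalues and conclude with Newton's method.
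\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Euler equations in a rotating frame and time-periodic patches}

Consider an ideal incompressible fluid filling $\R^2\cong\mathbb C$, observed from a frame that rotates with angular velocity $\Omega$. Its vorticity $\omega$ and relative velocity $u$ obey
\begin{equation}\label{euler}
\pd_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Psi,\qquad \Psi=\bN*\omega-\Omega|x|^2/2,\qquad \bN=\tfrac1{2\pi}\log|\cdot|,
\end{equation}
where $x^\perp=(-x_2,x_1)$. We are interested in time-periodic solutions. The scaling $(\omega,\Omega)\mapsto(c\,\omega(ct,\cdot),c\,\Omega)$ lets us take the period to be $2\pi$, and we write $\T=\R/2\pi\Z$. A \emph{classical periodic solution} is a compactly supported Lipschitz function $\omega$ on $\T\times\R^2$ that solves \eqref{euler} almost everywhere. Its velocity is $C^1$ in space and time.

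A \emph{periodic patch} is a weak solution $\omega=\sigma\mathbf 1_{\cD(t)}$, $t\in\T$, where $\sigma>0$ and $\cD(t)$ is a smooth Jordan domain. The domain enclosed by a counterclockwise curve $Y$ induces, per unit vorticity, the velocity
\[
\mathbf u[Y](x)=-\int_\T\bN(x-Y(\theta))\,Y_\theta(\theta)\,d\theta .
\]
Suppose that the particles on $\pd\cD(t)$ have a Diophantine rotation number $a_0$. Their motion is then smoothly conjugate to a rotation \cite{Yo}. Thus the boundary has a parametrization $X(\theta,t)$, $(\theta,t)\in\T^2$, which solves
\begin{equation}\label{patch}
P(X,\sigma,\Omega):=(\pd_t+a_0\pd_\theta)X-\sigma\,\mathbf u[X]\circ X+\Omega X^\perp=0 .
\end{equation}
Time-independent solutions are the steady rotating patches. The Kirchhoff ellipses are the examples
\begin{equation}\label{ellipse}
X_\kappa=e^{i\theta}+\kappa e^{-i\theta},\qquad a_0=\Omega=\sigma\alpha,\qquad \alpha=(1-\kappa^2)/4,\qquad 0<\kappa<1 .
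\end{equation}
Their aspect ratio is $(1+\kappa)/(1-\kappa)$. Love \cite{Lo} found that they oscillate linearly with the frequencies $\sigma\nu_k$, where
\begin{equation}\label{love}
\nu_k^2=(k\alpha-1/2)^2-\kappa^{2k}/4 .
\end{equation}

Radu and Stevenson \cite{RS} asked whether steady rotating patches are limits of regular solutions that perform the same motion, and they showed that the nondegenerate ones are. The question is more pressing for a patch that changes shape. If its edge is smoothed, then the vorticity gradient sits in a sheared, time-dependent flow, and one expects filaments to form and the oscillation to lose energy to them. Exact recurrence could therefore be an artifact of the discontinuity. We show that, under natural conditions on the patch, it is not.

\subsection{Survey of prior work}

Steady rotating patches were constructed near the disk by Burbea \cite{Bu}, along global branches by Hassainia, Masmoudi, and Wheeler \cite{HMW}, and with corners by Huang, Tong, and Zheng \cite{HTZ}. Castro, C\'ordoba, and G\'omez-Serrano \cite{CCG} found $C^2$ rotating vortices near the Rankine vortex, and Elgindi and Huang \cite{EH} smoothed the stationary Bahouri--Chemin patch. Garc\'ia, Hmidi, and Mateu \cite{GHM} obtained rotating solutions near nonconstant radial profiles. The general desingularization theorem of \cite{RS} is our starting point. All these solutions move rigidly, so no small divisors occur.

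Patches that change shape have been constructed by KAM and Nash--Moser methods. Berti, Hassainia, and Masmoudi \cite{BHM} found quasi-periodic patches near Kirchhoff ellipses. Further examples live in the disk \cite{HR}, near annuli \cite{HHR}, near leapfrogging point vortices \cite{HHM}, and near translating dipoles \cite{FHM}; see the survey \cite{Ga}. In each case the vorticity is piecewise constant. The explicit Ptolemaic vortices \cite{AY} also have a jump at their edge.

Smooth quasi-periodic solutions were obtained by Crouseilles and Faou \cite{CF} and by Enciso, Peralta-Salas, and Torres de Lizaur \cite{EPT}. These are assembled from compactly supported flows that are carried along without interacting or deforming. We know of no earlier work that desingularizes a nonrigid periodic patch.

Several of our tools have a history. The idea that a transported quantity should vary only on a Cantor set of invariant tori goes back to Grad \cite{Gr} in plasma equilibrium theory; see Kraus and Hudson \cite{KH}. Our moving frame is the one of de la Llave, Gonz\'alez, Jorba, and Villanueva \cite{LGJV}. The gain from integrating a small divisor across the layer is a form of velocity averaging \cite{GLPS}. Excluding resonances by moving eigenvalues monotonically is familiar from Wegner's estimate \cite{We} and from the work of Berti and Bolle \cite{BB}. Reading off regularity from translation invariance is a version of Angenent's parameter trick \cite{An}.

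\subsection{Main results and discussion}

Fix $m\in\N^+$. We call a map $X:\T^2\to\R^2$ \emph{symmetric} if
\[
X(\theta+2\pi/m,t)=e^{2\pi i/m}X(\theta,t)\quad\text{and}\quad X(-\theta,-t)=\overline{X(\theta,t)} .
\]
We call it \emph{antisymmetric} if the second identity holds with a minus sign instead. This is the time-dependent form of $m$-fold dihedral symmetry. The operator $P$ takes symmetric maps to antisymmetric ones. We write $\av{\cdot}$ for the mean over $\T^2$.

\begin{defn}[Admissible periodic patches]\label{adm}
A tuple $(X_0,a_0,\sigma_0,\Omega_0,m)$ with $\sigma_0>0$ is admissible if the following hold.
\begin{enumerate}
\item The map $X_0$ is smooth and symmetric, each $X_0(\cdot,t)$ is a counterclockwise embedding, and $P(X_0,\sigma_0,\Omega_0)=0$.
\item There are $\gamma_0,\tau>0$ such that $|l+ka_0|\ge\gamma_0k^{-\tau}$ for all $k\in\N^+$ and $l\in\Z$.
\item If $\vartheta=\arg\pd_\theta X_0$ is the angle of the tangent, then
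\[
\varpi:=2\Omega_0+2\,\frac{\av{|\pd_\theta X_0|^{-2}(\pd_t+a_0\pd_\theta)\vartheta}}{\av{|\pd_\theta X_0|^{-2}}}\notin[0,\sigma_0].
\]
\item The derivative of $P$ with respect to $(X,\sigma,\Omega)$, taken from smooth symmetric variations to smooth antisymmetric maps, has a linear right inverse that is continuous in the $C^\infty$ topology.
\end{enumerate}
\end{defn}

The third item is a twist condition. It says that the mean shears on the two sides of the boundary are nonzero and have the same sign; see \eqref{meanT}. The fourth item is our counterpart of the nondegeneracy condition in \cite{RS}. Under a second Diophantine condition it reduces to the surjectivity of a finite matrix; see the comment after Lemma \ref{patchinv}.

\begin{introthm}[Desingularization of admissible periodic patches]\label{thm1}
Let $(X_0,a_0,\sigma_0,\Omega_0,m)$ be admissible, let $\cD(t)$ be the domain enclosed by $X_0(\cdot,t)$, and let $p\in\N$. There exist $\ep_\star,C>0$ such that for every $0<\ep\le\ep_\star$ there is a classical periodic solution $\omega_\ep$, with angular velocity $\Omega_\ep$ and maximum $\sigma_\ep$, for which the following hold.
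\begin{enumerate}
\item We have $\omega_\ep\ge0$ and $\|\nabla\omega_\ep\|_{L^\infty}\le C/\ep$. At distance greater than $C\ep$ from $\pd\cD(t)$ we have $\omega_\ep=\sigma_\ep\mathbf 1_{\cD(t)}$.
\item We have the deviation estimate
\[
|\sigma_\ep-\sigma_0|+|\Omega_\ep-\Omega_0|+\sup_t\|\omega_\ep(t)-\sigma_0\mathbf 1_{\cD(t)}\|_{L^1}\le C\ep .
\]
\item There are a compact set $K\subset\R$ of positive measure and nested domains $\cD_a(t)$, $a\in K$, moving with the fluid, such that
\[
\omega_\ep(t)=\frac{\sigma_\ep}{|K|}\int_K\mathbf 1_{\cD_a(t)}\,da .
\]
Their boundaries have real analytic parametrizations that are within $C\ep$ of $X_0$ in $C^p(\T^2)$.
\item We have $\omega_\ep(t,x)=\omega_\ep(t,e^{2\pi i/m}x)=\omega_\ep(-t,\bar x)$.
\end{enumerate}
\end{introthm}

Our second result shows that Theorem \ref{thm1} applies to patches that do change shape.

\begin{introthm}[Existence of nonrigid admissible states]\label{thm2}
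For almost every $\kappa\in(0,1/2)$ and every sufficiently large even $n$, there is a sequence of admissible tuples with $m=2$ such that $X_0\to X_\kappa$ in $C^\infty$ and $\sigma_0\to1/\nu_n$. For each of them, $\cD(0)$ and $\cD(\pi)$ have different diameters.

Consequently, almost every Kirchhoff ellipse of aspect ratio less than three is a limit in $L^\infty_tL^1_x$ of nonnegative classical periodic solutions that are not rigid motions.
\end{introthm}

These patches are of the same type as the one-frequency solutions of \cite{BHM}. What is new in Theorem \ref{thm2} is their admissibility, and we give a short independent construction in order to prove it.

Theorem \ref{thm1} gives Lipschitz vorticity, whereas \cite{RS} gives smooth vorticity in the steady case. Here is the reason. If a periodic vorticity is $C^1$, then its level sets foliate an open region by invariant tori. In the presence of twist, a dense set of these tori is resonant, and classical perturbation theory suggests that such tori break. We therefore expect that Lipschitz cannot in general be improved to $C^1$, but we do not prove this. We also do not treat patches with several independent frequencies in the rotating frame.

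We now describe the proof. We replace the boundary of the patch by a layer of curves, labelled by their rotation numbers $a\in[a_0,a_0+\ep]$. The vorticity varies only across Diophantine labels. The linearized equations then behave differently in three ranges of the frequency $(k,l)$ dual to $(\theta,t)$.

At bounded frequencies the layer looks like the patch. Admissibility produces solutions of both the nonlinear and the linearized equations up to errors of any order $\ep^M$.

At frequencies much larger than $1/\ep$, the divisor $a+l/k$ enters the stream function only after integration in $a$. It then costs a logarithm, which the Biot--Savart law more than repays.

The main difficulty lies in between. A short wave on the patch has frequency close to $ka_0-\sigma_0/2$. On the layer, the shift $\sigma_0/2$ fades out as $k\ep$ grows. This creates new resonances with the period, which the arithmetic of the patch does not exclude. Moreover, the equations in this range are far from having constant coefficients. So the uniform invertibility used in \cite{RS} is not available. Instead we add a small constant $\zeta$ to all the rotation numbers. The relevant operator is self-adjoint, and its small eigenvalues increase with $\zeta$. There are only polynomially many of them, so some $\zeta$ makes the inverse bounded by a fixed power of $1/\ep$. That power does not depend on $M$, and Newton's method converges.

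Section \ref{sec2} computes the linearization and constructs the patches of Theorem \ref{thm2}. Section \ref{sec3} treats the layer and proves the main theorems. Appendix \ref{app} contains three tools from analysis.

\subsection{Conventions of notation}

Fourier modes on $\T^2$ are $e^{i(k\theta+lt)}$. Derivatives in $(\theta,t)$ are called \emph{angular}, and $\tau_y$ denotes translation by $y$ in these variables. For a compact set $S\subset\R$ of labels, we put $\cC^p(S)=C^p(\T^2;\mathrm{Lip}(S))$, with norm $\|\cdot\|_p$. For functions holomorphic in a complex strip around $\T^2$, we put $\|f\|_{p,\varrho}=\sup_{|y|<\varrho}\|\tau_{iy}f\|_p$.

Our unknowns are pairs $\x=(X,\lambda)$, where $\lambda$ is a finite list of parameters. To complexify, we regard $\R^2$ as a subset of $\mathbb C^2$ and extend $|\cdot|^2$ as a quadratic form. A map $F$ is \emph{$(p,\Lambda)$-regular at $\x_*$} if it is holomorphic on the complex ball $\|\x-\x_*\|_p<1/\Lambda$, is bounded there by $\Lambda$ in $\cC^0$, and commutes with small translations. We allow $F$ to depend linearly on further arguments. These are measured in $\cC^p$ and translated along with $\x$, and $\Lambda$ then bounds the operator norm.

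Suppose that $\x_*$ is smooth. By Lemma \ref{transl}, products, compositions, and angular derivatives of regular maps are then regular, with a larger $p$ and with $\Lambda$ replaced by a constant times a fixed power of $\Lambda$.

\section{Existence of admissible states}\label{sec2}

\subsection{The linearized equations}\label{lin}

We begin with identities that serve for both patches and layers. A \emph{layer} consists of an interval $J=[a_0,a_0+\ep]$, a probability measure $\mu$ with bounded density supported in a compact set $K\subset J$, and a map $X(a,\theta,t)$ which is, for each $t$, a bi-Lipschitz embedding of $J\times\T$ by counterclockwise curves. These curves bound nested domains $\cD_a(t)$, and the vorticity is $\omega=\sigma\int\mathbf 1_{\cD_a}\,d\mu(a)$. A \emph{patch} is the case $J=K=\{a_0\}$. In both cases we set
\begin{equation}\label{E}
E(X,\lambda)=DX-U,\qquad U=u\circ X,\qquad D=\pd_t+(a+\zeta)\pd_\theta .
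\end{equation}
Here $u$ is the velocity \eqref{euler}, $\lambda$ lists the parameters in $u$ that we allow to vary, and $\zeta=0$ for a patch. The multiplier $D^{-1}$ is defined to vanish on the mode $(0,0)$.

Let $w(a)$ be the value of $\omega-2\Omega$ on the curve with label $a$. For a patch we take the average of the two sides, $w=\sigma/2-2\Omega$. With $\vartheta=\arg X_\theta$, define
\begin{equation}\label{frame}
N=-\frac{X_\theta^\perp}{|X_\theta|^2},\qquad T=\frac{2D\vartheta-w}{|X_\theta|^2}.
\end{equation}
We decompose variations as $Z=\xi X_\theta+\eta N$, so that $\eta=\det(Z,X_\theta)$. If $X$ and $Z$ are symmetric, then $\eta$ is even and $\xi$ is odd in $(\theta,t)$. For an antisymmetric map these parities are reversed. If we evaluate $T$ on a periodic patch with $w=\omega-2\Omega$ for some constant $\omega$, then
\begin{equation}\label{meanT}
\av T=\av{|X_\theta|^{-2}}\,(\varpi-\omega).
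\end{equation}
Finally, with a prime denoting evaluation at $(a',\theta',t)$, we put
\[
\bS(\eta\mu)=\iint\bN(X-X')\,\eta'\,d\theta'd\mu(a'),\qquad
\bB\eta=\sigma\iint\nabla^\perp\bN(X-X')\,\eta'\,d\theta'd\mu(a').
\]
For a patch the second integral is a principal value, and we write $\bS\eta$ for the first.

\begin{lem}[Linearization in the moving frame]\label{linlem}
The derivative of $E$ is
\begin{equation}\label{dE}
dE(Z,\dot\lambda)=\cL(Z,\dot\lambda)+\xi E_\theta+\eta|N|^2E_\theta^\perp,
\end{equation}
where
\[
\cL(Z,\dot\lambda)=(D\xi+T\eta)X_\theta+(D\eta)N-\bB\eta+\pd_\lambda E\,\dot\lambda .
\]
The $N$-component of $-\bB\eta$ is $\sigma\pd_\theta\bS(\eta\mu)$. These statements remain true if a harmonic polynomial with time-dependent coefficients is added to $\Psi$.
\end{lem}

\begin{proof}
Differentiate the integral defining $U$, and integrate the term containing $Z'_\theta$ by parts. Since $(v\cdot Z')X'_\theta-(v\cdot X_\theta')Z'=\eta'v^\perp$ for every vector $v$, the variation of $U$ is $AZ+\bB\eta$ with $A=\nabla u\circ X$. For a patch the integrals are principal values, and $A$ is the average of the two one-sided gradients. The matrix $A$ is trace free with curl $w$, so
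\begin{equation}\label{A}
AX_\theta=U_\theta,\qquad AX_\theta^\perp=-wX_\theta-U_\theta^\perp .
\end{equation}
Insert $U_\theta=DX_\theta-E_\theta$ and $DX_\theta=(D\log|X_\theta|)X_\theta+(D\vartheta)X_\theta^\perp$. The result is
\begin{equation}\label{DA}
(D-A)X_\theta=E_\theta,\qquad (D-A)N=TX_\theta+|N|^2E_\theta^\perp,
\end{equation}
which proves \eqref{dE}. The claim about $\bB$ follows from $\det(v^\perp,X_\theta)=-v\cdot X_\theta$. A harmonic addition to $\Psi$ does not affect \eqref{A}.
\end{proof}

Suppose that $\av T\ne0$ and that the rotation numbers are Diophantine. If $\av{f_1}=0$, then the system $D\eta=f_1$, $D\xi+T\eta=f_2$ is solved by
\begin{equation}\label{tri}
\eta=D^{-1}f_1+\av{f_2-TD^{-1}f_1}/\av T,\qquad \xi=D^{-1}(f_2-T\eta),
\end{equation}
and $\eta$ is unique. The condition $\av{f_1}=0$ holds whenever $f=f_1N+f_2X_\theta$ is antisymmetric.

We invert $\cL$ in two stages. Let $\Pi$ be the projection onto the modes with $|k|+|l|\le k_0$, and let $\Pi^\perp=I-\Pi$. The first stage is the system
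\begin{equation}\label{high}
(D\xi+T\eta)X_\theta+(D\eta)N-\bB\Pi^\perp\eta=f\quad\text{on }K\times\T^2 .
\end{equation}
To solve it, one finds $\eta^+=\Pi^\perp\eta$ from the closed equation
\begin{equation}\label{closed}
D\eta^++\sigma\Pi^\perp\pd_\theta\bS(\eta^+\mu)=\Pi^\perp f_1,
\end{equation}
and then applies \eqref{tri} to $f+\bB\eta^+$. When \eqref{closed} is uniquely solvable, we denote the result by $Z=Rf$ and $\eta=R^{\mathrm n}f$. For a layer we extend $Z$ from $K$ to $J$, affinely across the gaps and by constants at the ends. This does not increase its norms.

The second stage concerns the operator
\[
\bM(\beta,\dot\lambda)=\beta-\Pi R^{\mathrm n}(\bB\beta-\pd_\lambda E\,\dot\lambda).
\]
Here $\beta=\Pi\beta\in\cC^0(K)$ is real, even, and $2\pi/m$-periodic in $\theta$. The definitions and the uniqueness of $\eta$ in \eqref{high} give two implications:
\begin{align}
\bM(\beta,\dot\lambda)=\Pi R^{\mathrm n}f\ &\Longrightarrow\ \cL\big(R(f+\bB\beta-\pd_\lambda E\,\dot\lambda),\dot\lambda\big)=f,\label{M1}\\
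\cL(Z,\dot\lambda)=\bB\beta+f\ &\Longrightarrow\ \bM(\beta+\Pi\eta,\dot\lambda)=\beta+\Pi R^{\mathrm n}f.\label{M2}
\end{align}

The following form of Newton's method is proved in Appendix \ref{app}. In it, $E$ is restricted to labels in $K$.

\begin{prop}[Newton's method with polynomial bounds]\label{newton}
For every $p\ge1$ there is $q$ with the following property. Let $\Lambda\ge\max\{2,k_0\}$ and $0<\varrho\le1/\Lambda$, and let $\x_*$ be real, symmetric, and analytic. Assume the following.
\begin{enumerate}
\item The maps $X_\theta$, $N$, $E$, and $(f,\beta,\dot\lambda)\mapsto R(f+\bB\beta-\pd_\lambda E\,\dot\lambda)$ are $(p,\Lambda)$-regular at $\x_*$.
\item At $\x_*$, the operator $\bM$ has a linear right inverse of norm at most $\Lambda$.
\item For complex $y$ with $|y|\le2\varrho$, we have $\|\tau_y\x_*-\x_*\|_p\le1/(4\Lambda)$.
\end{enumerate}
If $\|E(\x_*)\|_{0,\varrho}\le(\varrho/\Lambda)^q$, then $E$ has a real symmetric zero $\x$ with
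\[
\|\x-\x_*\|_{p,\varrho/2}\le(\Lambda/\varrho)^q\|E(\x_*)\|_{0,\varrho}.
\]
If the data depend continuously on further parameters, with uniform constants, then so does $\x$.
\end{prop}

\subsection{Pulsating Kirchhoff vortices}

For patches, the first stage of the inversion needs only an arithmetic condition.

\begin{lem}[High modes on a patch]\label{patchinv}
Let $a_0$ be Diophantine, and let $X_*$ be a smooth family of embedded curves. Let $\Sigma\subset(0,\infty)$ be compact, and suppose that for $\sigma\in\Sigma$ we have $\av T\ne0$ and
\begin{equation}\label{mel}
|l+ka_0-\sigma/2|\ge\gamma k^{-\tau}\quad\text{for all }k\in\N^+,\ l\in\Z .
\end{equation}
If $k_0$ is large, then $E$, $\bB$, and $R$ are regular at $X_*$, uniformly and continuously in $\sigma\in\Sigma$.
\end{lem}

\begin{proof}
The kernel of $\bS$ is $\bN(e^{i\theta}-e^{i\theta'})$ plus a remainder. The kernel of $\bB$ is a multiple of $N\cot((\theta-\theta')/2)$ plus a remainder. Both remainders lie in $C^{p-2}$ and are holomorphic in $X\in C^p$. Hence $E$ and $\bB$ are regular.

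It also follows that $D+\sigma\pd_\theta\bS=\mathbf d+\mathbf r$. Here $\mathbf d$ has the symbol $i(l+ka_0-\frac\sigma2\operatorname{sgn}k)$, and $\mathbf r$ gains any prescribed number of $\theta$-derivatives if $p$ is large. By \eqref{mel}, the symbol has modulus at least $c(1+|l|)(1+|k|)^{-\tau-1}$ for $(k,l)\ne0$. Therefore $\mathbf d^{-1}\Pi^\perp\mathbf r$ has norm $O(1/k_0)$ on $L^2(\T^2)$, and a Neumann series solves \eqref{closed} uniquely. Lemma \ref{transl} and \eqref{tri} show that $R$ is regular. Continuity in $\sigma$ follows from that of $\mathbf d^{-1}$, after increasing $p$.
\end{proof}

At a solution of \eqref{patch} we have $dE=\cL$. So, in the setting of the lemma, \eqref{M1} and \eqref{M2} show that the fourth item of Definition \ref{adm} holds exactly when the finite matrix $\bM$, formed with $\lambda=(\sigma,\Omega)$, is surjective.

\begin{prop}[Nondegenerate pulsating ellipses]\label{puls}
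For almost every $\kappa_*\in(0,1/2)$ and every even $n\ge4$, the following holds with $\sigma_*=1/\nu_n(\kappa_*)$ and $a_0=\sigma_*\alpha(\kappa_*)$. There is a sequence of solutions of \eqref{patch} that satisfy items (1), (2), and (4) of Definition \ref{adm} with $m=2$, and that have the form
\begin{equation}\label{exp}
X=X_\kappa+sZ+O(s^2)\text{ in every }C^p,\qquad \Omega=a_0+O(s^2),\qquad \sigma\alpha(\kappa)=a_0 .
\end{equation}
Along the sequence, $0<s\to0$ and $\sigma\to\sigma_*$. The map $Z$ stays bounded in every $C^p$, and its $N$-component is
\begin{equation}\label{mode}
\eta=A_n^-\cos n\theta\cos t+\sin n\theta\sin t,\qquad\text{where } A_k^\pm=ka_0-\tfrac\sigma2(1\pm\kappa^k).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: choice of parameters.} For $k\ge3$, the function $\nu_k^2$ is a polynomial of degree $2k$ in $\kappa$. Also $\nu_2=0$, and $\nu_n^2>0$ on $(0,1/2)$. Hence, outside a countable set of $\kappa_*$, we have $(\nu_n/\alpha)'\ne0$ and
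\begin{equation}\label{nonres}
l^2\nu_n^2\ne\nu_k^2\quad\text{for all even }k\ge2\text{ and all }l\ge1\text{ with }(k,l)\ne(n,1).
\end{equation}
The analytic functions $1,\alpha,\nu_n$ are linearly independent. By Pyartli's theorem \cite{Py}, the values of linearly independent analytic functions form a Diophantine vector at almost every point. So we may assume that $a_0$ is Diophantine and that $|l+ka_0-\sigma_*/2|\ge2\gamma k^{-\tau}$ for $k\geq 1$.

Let $\Sigma$ be the set of $\sigma$ in a small closed interval around $\sigma_*$ that satisfy \eqref{mel} with the exponent $\tau+2$. An excluded interval that comes within $r$ of $\sigma_*$ has $k\ge cr^{-1/\tau}$. These intervals have total length $O(r^{1+1/\tau})$, so $\Sigma$ accumulates at $\sigma_*$ from both sides. For $\sigma$ near $\sigma_*$, define $\kappa$ by $\sigma\alpha(\kappa)=a_0$.

\emph{Step 2: linearization at an ellipse.} We temporarily add the term $\varsigma H(x)\cos t$ to $\Psi$, where $\varsigma\in\R$ and $H$ is the harmonic polynomial with $H\circ X_\kappa=\cos n\theta$. We take $\lambda=(\Omega,\varsigma)$, and we let translations act also on the coefficient $\varsigma\cos t$.

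The flow inside the ellipse is linear, so the transversal field $X_\kappa$ solves the variational equation of that flow. By \eqref{DA}, the mean of $T$ vanishes when $w=\sigma-2\Omega$. Thus $\varpi=\sigma$, and $\av T\neq0$ when $w=\sigma/2-2\Omega$. So Lemma \ref{patchinv} applies.

From $|X_\kappa-X_\kappa'|=|e^{i\theta}-e^{i\theta'}|\,|1-\kappa e^{-i(\theta+\theta')}|$ we obtain $\bS1=0$ and
\begin{equation}\label{Sell}
\bS\cos k\theta=-\frac{1+\kappa^k}{2k}\cos k\theta,\qquad \bS\sin k\theta=-\frac{1-\kappa^k}{2k}\sin k\theta .
\end{equation}
Hence $D+\sigma\pd_\theta\bS$ sends $\eta_1\cos k\theta\cos lt+\eta_2\sin k\theta\sin lt$ to
\[
(l\eta_2-A_k^+\eta_1)\sin k\theta\cos lt+(A_k^-\eta_2-l\eta_1)\cos k\theta\sin lt .
\]
Take $\sigma=\sigma_*$. For $l=0$ we have $A_2^+=-\sigma\kappa^2$, and $A_k^+\ge\sigma/5$ for $k\ge4$. For $l\ge1$ the determinant is $l^2-\sigma^2\nu_k^2$. By \eqref{nonres} it vanishes only at $(n,1)$, and by \eqref{mel} it is otherwise bounded below in modulus by $ck^{-\tau-2}$. The modes with $k=0$ and $l\neq0$ are trivially invertible. The variation $\dot\varsigma$ contributes $-n\dot\varsigma\sin n\theta\cos t$, which makes the block $(n,1)$ surjective.

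We can therefore solve the $N$-component of $\cL(Z,\dot\lambda)=f$ for every smooth antisymmetric $f$. The choice of $\xi$ then solves the full equation up to a constant multiple of $X_\theta$. Differentiating the family \eqref{ellipse} in $\kappa$ at fixed $\sigma$ shows that $X_\theta$ is also in the range. So $\cL$ is surjective, and by \eqref{M2} so is $\bM$. The latter property persists for nearby $\x$ and nearby $\sigma\in\Sigma$.

\emph{Step 3: removal of the forcing.} For each $\sigma$ near $\sigma_*$, the function \eqref{mode} solves the $N$-component of the homogeneous linearized equation, with $\dot\Omega=0$ and
\[
\dot\varsigma=\varsigma_1(\sigma):=(1-A_n^+A_n^-)/n=(1-a_0^2\nu_n^2/\alpha^2)/n .
\]
By Step 1, $\varsigma_1$ has a simple zero at $\sigma_*$. The equation for $\xi$ involves only the modes $l=\pm1$, so it is solvable. We obtain an analytic solution $Z$ that depends smoothly on $\sigma$.

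At the point $\x_*=(X_\kappa+sZ,\ a_0,\ s\varsigma_1)$, the error $E$ and its total derivative in $\sigma$ are $O(s^2)$ on a fixed strip. For $\sigma\in\Sigma$ and small $s$, Proposition \ref{newton} gives a zero $\x=\x_*+O(s^2)$. Its forcing coefficient $\varsigma(s,\sigma)=s\varsigma_1(\sigma)+O(s^2)$ is continuous.

Fix a small $s_1>0$. If $\varsigma(s_1,\sigma_*)=0$, then we have an unforced solution. Otherwise, choose $\sigma\in\Sigma$ very close to $\sigma_*$, on the side where $\varsigma_1(\sigma)$ and $\varsigma(s_1,\sigma_*)$ have opposite signs. Then $\varsigma(\cdot,\sigma)$ changes sign on $(0,s_1]$, so it has a zero there. Letting $s_1\to0$ gives the sequence \eqref{exp}.

\emph{Step 4: nondegeneracy.} At such a solution, the derivative of $E$ in $(X,\Omega,\varsigma)$ has a continuous right inverse by \eqref{M1}, with uniform bounds. Now let $\sigma$ vary as well. The full derivative sends $\pd_\sigma(\x_*,\sigma)$ to a term of size $O(s^2)$. Correcting with the right inverse, we find an element of its kernel with $\dot\varsigma=s\varsigma_1'(\sigma)+O(s^2)\ne0$. So $\pd_\varsigma E$ lies in the range of the derivative in $(X,\sigma,\Omega)$. This gives item (4).
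\end{proof}

\subsection{The twist condition}

The ellipse itself has $\varpi=\sigma$, which is the borderline case of Definition \ref{adm}. We show that the pulsation moves $\varpi$ in the favorable direction.

\begin{prop}[Twist of pulsating ellipses]\label{twist}
If $n$ is large, depending on $\kappa_*$, then the solutions of Proposition \ref{puls} satisfy $\varpi>\sigma$ along a subsequence.
\end{prop}

\begin{proof}
In this proof $T$ is computed with $w=\sigma-2\Omega$. By \eqref{meanT} we must show that $\av T>0$. We first let $s\to0$ with $n$ fixed, and then take $n$ large.

\emph{Step 1: averaging.} Use the area-preserving coordinates $(I,\theta)$ given by $x=rX_\kappa(\theta)$ and $I=(1-\kappa^2)r^2/2$. Inside the patch, and up to a function of time,
\[
\Psi=a_0I+s\psi_1+s^2\psi_2 .
\]
Here $\psi_1$ is the harmonic polynomial with boundary values $\sigma\bS\eta$. The function $\psi_2$ is harmonic, and it is bounded in every $C^p$ up to the boundary by \eqref{exp} and the proof of Lemma \ref{oneside}. We extend $\psi_2$ smoothly and pass to a subsequence along which it converges.

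By \eqref{DA}, $T$ is characterized by $(D-A)N=TX_\theta$. Replacing $N$ with $N+cX_\theta$ changes $T$ by $Dc$. Therefore $\av T$ is invariant under time-periodic area-preserving changes of variables. Since $a_0$ is Diophantine and $\av{\psi_1}=0$, two steps of classical averaging bring the Hamiltonian $\Psi$ to the form $h(I)+O(s^3)$, with
\[
h=a_0I+s^2\av{\psi_2}-\frac{s^2}2\pd_IQ,\qquad Q=\sum_{(k,l)\ne0}\frac{k\,|\widehat\psi_1(I,k,l)|^2}{l+ka_0}.
\]
In the new variables the invariant torus is, up to $O(s^3)$, a translate of $(I,\theta)$ with $I$ constant. It follows that
\begin{equation}\label{Tin}
\av T=s^2\big(\tfrac12\pd_I^3Q-\pd_I^2\av{\psi_2}\big)\big|_{r=1}+o(s^2).
\end{equation}
On the right we may take the limiting $\psi_2$ and set $(\kappa,\sigma)=(\kappa_*,\sigma_*)$.

\emph{Step 2: the first term.} Let $F_n$ be the polynomial with $F_n(z+\kappa/z)=z^n+(\kappa/z)^n$. Since $A_n^-=1+O(\kappa^n)$, formula \eqref{Sell} gives
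\[
\psi_1=-\frac{\sigma}{2n}\operatorname{Re}\Big[F_n(x)\big((1+O(\kappa^n))e^{-it}+O(\kappa^n)e^{it}\big)\Big],
\]
with real coefficients. Put $r=1+y/n$, and write $\widehat\psi_1(I,n-2j,-1)=-\frac\sigma{4n}c_j(y)$ for $0\le j\le n$. The solution $z'$ near $z$ of $z'+\kappa/z'=r(z+\kappa/z)$ satisfies
\[
\frac{z'}z=1+\frac yn\,\frac{1+\kappa z^{-2}}{1-\kappa z^{-2}}+O(n^{-2}).
\]
Hence, as $n\to\infty$,
\[
\sum_jc_j(y)v^j\to\exp\Big(y\,\frac{1+\kappa v}{1-\kappa v}\Big),
\]
uniformly for complex $|y|\le1$ and $|v|\le3/2$. The $c_j$ therefore decay geometrically in $j$, uniformly in $n$. Their limits are $c_0=e^y$ and $c_j=2\kappa^j(y+jy^2)+O(y^3)$ for $j\ge1$.

The corresponding divisors are
\[
(n-2j)a_0-1=\tfrac\sigma2\big(1-j(1-\kappa^2)+o(1)\big),
\]
and the last factor stays away from zero. It follows that $\pd_I^3Q|_{r=1}/(\sigma n^2)$ converges to a positive multiple of
\[
8+48\sum_{j\ge1}\frac{j\kappa^{2j}}{1-j(1-\kappa^2)}\ \ge\ 8+48\Big(1-4\sum_{j\ge2}4^{-j}\Big)=40 .
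\]
Here we used $\kappa<1/2$, which gives $j(1-\kappa^2)-1\ge j/4$ for $j\ge2$.

\emph{Step 3: the second term.} We show that $|\pd_I^2\av{\psi_2}|\le C\sigma$ at $r=1$. In this step constants are independent of $n$.

Let $\cD'$ be the Kirchhoff ellipse, with horizontal major axis, that has the same $\sigma$, $\Omega$, and area as the patch. It is within $O_n(s^2)$ of $X_\kappa$. The difference $\rho_t=\mathbf 1_{\cD(t)}-\mathbf 1_{\cD'}$ is supported within distance $Cs$ of $\pd\cD'$. Denote its time average by $\bar\rho$.

Average the weak form of \eqref{euler} over a period against a test function $\chi(x)$. The term quadratic in $\rho_t$ is at most $C\sigma^2\|\chi\|_{C^2}\|\rho_t\|_{L^1}^2$, because $\nabla^\perp\bN$ is odd. With $u'$ the velocity of the ellipse, this yields
\[
\Big|\int\bar\rho\,\chi^\sharp\Big|\le Cs^2\|\chi\|_{C^2},\qquad
\chi^\sharp=\sigma^{-1}u'\cdot\nabla\chi+\int_{\pd\cD'}\bN(\cdot-x)\,d\chi(x).
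\]
The function $\chi^\sharp$ is Lipschitz near $\cD'$, with norm at most $C\|\chi\|_{C^3}$.

Project $\bar\rho$ to the nearest points of $\pd\cD'$. This produces a density $\bar\eta\,d\theta$ that is even, $\pi$-periodic, and of mean zero. The projection changes integrals against $1$-Lipschitz functions by at most $Cs^2$. On $\pd\cD'$ we have $\chi^\sharp=(\alpha+\bS)\chi_\theta$, with $\alpha$ and $\bS$ those of $\cD'$. Choose $\chi=\sin k\theta$ there, with $k$ even. By \eqref{Sell} and the lower bounds on $|A_k^+|/\sigma$, the Fourier coefficients of $\bar\eta$ are at most $Cs^2k^3$.

Thus $\bN*\bar\rho=O(s^2)$, together with its derivatives, on compact subsets of the ellipse. The stream function of $\cD'$ is quadratic there, and $\psi_1$ has time average zero. So on such subsets the time average of $\psi_2$ is a quadratic polynomial plus $O(\sigma)$.

Finally, if $\psi$ is harmonic in the ellipse, then $\psi(r(z+\kappa/z))$ has the same mean on $|z|=1$ as on $|z|=\sqrt\kappa$. So $\av{\psi_2}$ is determined by the values of $\psi_2$ on the focal segment. Quadratic polynomials contribute affine functions of $I$. This proves the claimed bound, and the coefficient of $s^2$ in \eqref{Tin} is positive for large $n$.
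\end{proof}

\section{Analysis near admissible states}\label{sec3}

Fix an admissible tuple. We now work with layers on $J=[a_0,a_0+\ep]$, with $\lambda=(\sigma,\Omega)$, and with measures $\mu$ of density at most $2/\ep$. Constants never depend on $\ep$, $\zeta$, or $\mu$, and each estimate is asserted for $\ep$ sufficiently small. We call a layer \emph{uniform} if its $\cC^p(J)$ norms and its bi-Lipschitz constant are bounded independently of $\ep$.

\subsection{Preliminary estimates on thin layers}

Let $\sE=L^2(\T_t;H^1(J\times\T_\theta))$. We regard densities such as $\eta\mu$ as elements of the dual space $\sE^*$.

\begin{lem}[Holomorphic dependence on the layer]\label{holo}
Let $X_*$ be a uniform layer, and let the parameters be bounded.
\begin{enumerate}
\item The map $X\mapsto\bS\in\mathscr L(\sE^*,\sE)$ is holomorphic and uniformly bounded on a ball of fixed radius in $\cC^1(J)$. It satisfies $\tau_y\bS_X\tau_{-y}=\bS_{\tau_yX}$.
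\item The maps $E$ and $\ep\bB$, with values in $\cC^0(J)$, are regular with constants independent of $\ep$. For $\bB$ it suffices to control the angular derivatives of $\eta$ in the supremum norm.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $t$. Let $\mathcal H$ be the space of functions on $\R^2$ with finite Dirichlet integral and mean zero on a fixed large circle. Consider the potential of a density $\rho$ pushed forward by $X$. Inside that circle it equals, up to a fixed multiple of the mass of $\rho$, the solution $\phi\in\mathcal H$ of
\[
\int\nabla\phi\cdot\nabla\chi=-\rho(\chi\circ X)\quad\text{for all }\chi\in\mathcal H .
\]
Using a linear Lipschitz extension operator and a cutoff, write $X=\Theta\circ X_*$. Here $\Theta-\mathrm{id}$ is linear in $X-X_*$, is small in the Lipschitz norm, and is supported inside the circle. Then $\phi\circ\Theta$ solves the same problem with $X_*$ in place of $X$ and with the coefficient matrix $\det\nabla\Theta\,(\nabla\Theta)^{-1}(\nabla\Theta)^{-\mathsf T}$. This matrix is holomorphic in $X$ and close to the identity in $L^\infty$. Moreover, $\chi\mapsto\chi\circ X_*$ is uniformly bounded from $\mathcal H$ to $H^1(J\times\T)$. A Neumann series now proves the bounds in the first item. The translation identity follows from the integral formula for $\bS$.

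For complex $X$ in the ball, $|X-X'|^2/|X_*-X_*'|^2$ is uniformly close to one. The kernels of $U$ and $\bB$ are integrable in $(a',\theta')$. So $U$ and $\ep\bB\eta$ are holomorphic and bounded with values in $L^\infty$, and Lemma \ref{transl} gives the same for their angular derivatives.

It remains to control one derivative in $a$. We have $U_a=AX_a$, and \eqref{A} expresses $A$ through $X_\theta$, $U_\theta$, and $w$. The same formula holds for $\bB\eta$. Indeed, $\bB\eta$ is the composition with $X$ of a divergence-free $H^1_{\rm loc}$ field whose curl is $\sigma\eta\,(d\mu/da)/|\det(X_a,X_\theta)|$. Both formulas persist for complex $X$ by analytic continuation, and they give the required bounds.
\end{proof}

\subsection{Consequences of admissibility}

The twist and nondegeneracy conditions let us solve the equations to every order in $\ep$.

\begin{prop}[Approximate solutions and approximate inverses]\label{approx}
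Let $M\in\N^+$ and $|\zeta|\le\ep$. There is a symmetric $\x_*=(X_*,\sigma_*,\Omega_*)$, depending on $(\ep,\zeta,\mu)$, such that the following hold for every $p$. The constants $C$ and $p'$ depend only on $p$, $M$, and the patch.
\begin{enumerate}
\item The layer $X_*$ is uniform, $|\av T|\ge1/C$, and $\|E(\x_*)\|_{\cC^p(J)}\le C\ep^M$. Moreover,
\[
\sup_{a\in J}\|X_*(a,\cdot)-X_0\|_{C^p}+|\sigma_*-\sigma_0|+|\Omega_*-\Omega_0|\le C\ep .
\]
\item In $\cC^p(J)$, the point $\x_*$ is $C^1$ in $\zeta$ and Lipschitz in $\mu$ for the total variation norm, with constants $C$.
\item There is a linear map $f\mapsto(Z,\dot\lambda)$, from antisymmetric maps on $J\times\T^2$ to symmetric variations, such that at $\x_*$
\[
\|Z\|_p+|\dot\lambda|\le C\|f\|_{p'},\qquad \|\cL(Z,\dot\lambda)-f\|_p\le C\ep^M\|f\|_{p'} .
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: rescaling.} Write $a=a_0+\ep b$, and regard $\mu$ as a measure in the variable $b\in[0,1]$. We parametrize Lipschitz functions of the label by
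\[
X=X^\flat+\ep\int_0^bY\,db',\qquad X^\flat\in C^\infty(\T^2),\quad Y\in C^\infty(\T^2;L^\infty(0,1)).
\]
The norms of $X$ in $\cC^p(J)$ are uniformly equivalent to those of the pair $(X^\flat,Y)$.

We consider only $X^\flat$ near $X_0$, and bounded $Y$ for which $\det(Y,X^\flat_\theta)$ is bounded away from zero and has the sign of $-\varpi$. For small $\ep>0$, such an $X$ is uniformly bi-Lipschitz. Indeed, in tubular coordinates around $X^\flat$, the normal coordinate of $X$ has $a$-derivative bounded away from zero and $\theta$-derivative $O(\ep)$. The tangential coordinate has bounded $a$-derivative and $\theta$-derivative $1+O(\ep)$.

The curves are therefore nested in a fixed order. It follows that $w=\sigma\mathsf m(b)-2\Omega$, where $\mathsf m(b)=\mu([0,b])$ if $\varpi>0$ and $\mathsf m(b)=\mu([b,1])$ if $\varpi<0$. In the same coordinates, $E$ is represented by
\[
\mathcal G(\ep,\zeta,\x)=\big(E|_{b=0},\ \pd_aE\big)=\big(E|_{b=0},\ DY+X_\theta-AY\big),
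\]
where $A$ is determined by \eqref{A} and
\[
U(b)=\sigma\int\mathbf u[X(b')]\circ X(b)\,d\mu(b')-\Omega X(b)^\perp .
\]
The sign of $b-b'$ determines on which side of $X(b')$ the curve $X(b)$ lies. Lemma \ref{oneside} therefore shows that $\mathcal G$ is smooth up to $\ep=0$, in the following sense. For every $p$ there is $p'$ such that $\mathcal G$ is a $C^p$ map from $p'$ angular derivatives to $p$ angular derivatives, with locally uniform bounds. These bounds are uniform in $\mu$, on which $\mathcal G$ depends affinely.

\emph{Step 2: the limit $\ep=\zeta=0$.} Here the first component of $\mathcal G$ is $P(X^\flat,\sigma,\Omega)$, which does not involve $Y$. At the admissible patch, write $Y=\xi X_\theta+\eta N$. By \eqref{DA}, the second component of $\mathcal G$ is
\[
(D\xi+T\eta+1)X_\theta+(D\eta)N,\qquad\text{now with }D=\pd_t+a_0\pd_\theta .
\]
By \eqref{meanT}, $\av T$ is a positive multiple of $\varpi-\sigma_0\mathsf m(b)$. The twist condition bounds it away from zero, uniformly in $b$ and $\mu$. So we obtain a zero $\x_0$ of $\mathcal G(0,0,\cdot)$ by taking
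\[
\eta=-1/\av T,\qquad \xi=D^{-1}T/\av T .
\]
This $\eta$ has the sign required in Step 1.

The derivative of $\mathcal G(0,0,\cdot)$ at $\x_0$ is block triangular. Its first diagonal block has a right inverse by nondegeneracy, and its second has one by \eqref{tri}. Hence it has a linear right inverse $G$ on antisymmetric data. Each norm of $Gf$ is bounded by some norm of $f$. Both $\x_0$ and $G$ are bounded and Lipschitz as functions of $\mu$.

\emph{Step 3: iteration.} Define $\x_{j+1}=\x_j-G\,\mathcal G(\ep,\zeta,\x_j)$. Since $|\zeta|\le\ep$, we have $\mathcal G(\ep,\zeta,\x_0)=O(\ep)$ in every norm. If $\x-\x_0=O(\ep)$ in every norm, then Step 1 gives
\begin{equation}\label{gain}
\|f-d_\x\mathcal G(\ep,\zeta,\x)\,Gf\|_p\le C\ep\|f\|_{p'} .
\end{equation}
The fundamental theorem of calculus and induction now show that $\mathcal G(\ep,\zeta,\x_j)=O(\ep^{j+1})$ and $\x_j-\x_0=O(\ep)$ in every norm. Set $\x_*=\x_M$. This gives the first item. The second follows because $\x_M$ is obtained by finitely many smooth operations.

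For the third item, use the operator $G\sum_{j<M}(I-d_\x\mathcal G\,G)^j$. By \eqref{gain}, it inverts $dE$ up to an error $O(\ep^M)$. By \eqref{dE} and the first item, $dE-\cL$ is also $O(\ep^M)$.
\end{proof}

\subsection{Quantitative invertibility}

Proposition \ref{approx} loses derivatives, so it says nothing about waves of length comparable to $\ep$. We now treat these. Define
\[
\bV\Phi=-\sigma\,(\Pi^\perp D^{-1}\pd_\theta\Phi)\,\mu .
\]
In terms of $\Phi=\sigma\bS(\eta^+\mu)$, equation \eqref{closed} is equivalent to
\begin{equation}\label{BS}
(I-\bS\bV)\Phi=\sigma\bS\big((\Pi^\perp D^{-1}f_1)\mu\big),\qquad \eta^+=\Pi^\perp D^{-1}(f_1-\Phi_\theta).
\end{equation}
It is essential that the exponents in the next statement do not depend on $M$.

\begin{prop}[Removal of resonances]\label{wegner}
Let $M\in\N^+$. There is $k_0$ such that, for every small $\ep$, we can find $\zeta\in[0,\ep]$ and a compact set $K\subset J$ with the following properties.
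\begin{enumerate}
\item We have $|K|\ge\ep/2$, and $|a+\zeta+l/k|\ge\ep^{30}|k|^{-3}$ for all $a\in K$, $k\ne0$, and $l\in\Z$.
\item Let $\mu$ be normalized Lebesgue measure on $K$, and let $\x_*$ be given by Proposition \ref{approx}. At $\x_*$, we have
\[
\|\bV\|_{\sE\to\sE^*}\le C\ep^{-7},\qquad \|(I-\bS\bV)^{-1}\|_{\sE\to\sE}\le C\ep^{-21}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Set $L=\ep^{-2}$ and $\delta=\ep^6$. Split $\bV=\bV_1+\bV_2+\bV_3$, according to whether $|k|+|l|$ lies in $(k_0,L]$, in $(L,2L]$, or in $(2L,\infty)$. All these operators are diagonal in $(k,l)$ and vanish when $k=0$. For a function $v$ on $J$ we have
\[
\sup|v|^2\le C\big(\ep^{-1}k^{-2}+|k|^{-1}\big)\int_J\big(|v'|^2+k^2|v|^2\big).
\]
So the $(k,l)$ block of $\bV$ has norm at most
\begin{equation}\label{block}
C\big(\ep^{-1}k^{-2}+|k|^{-1}\big)\int\frac{d\mu(a)}{|a+\zeta+l/k|}.
\end{equation}

\emph{Step 1: a self-adjoint family.} Let $K_1$ be the set of $a\in J$ such that $|a+l/k|\ge2\delta$ whenever $0<|k|\le2L$. Then $|J\setminus K_1|\le CL^2\delta=C\ep^2$. Let $\mu_1$ be normalized Lebesgue measure on $K_1$. In the first three steps we use $\mu_1$ and its approximate solution, and we let $\zeta$ range over $[0,\delta/10]$.

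Let $\mathscr F$ be the subspace of $L^2(d\mu_1\,d\theta\,dt)$ spanned by the modes with $k\ne0$ and $k_0<|k|+|l|\le2L$. Let $\iota:\sE\to\mathscr F$ be restriction followed by orthogonal projection, so that $\|\iota\|^2\le C/\ep$. On $\mathscr F$, consider the bounded self-adjoint operator
\[
\mathbf H(\zeta)=\mathbf D(\zeta)+\mathbf C(\zeta),\qquad \mathbf D=a+\zeta+l/k,\qquad \mathbf C=\sigma_*\,\iota\,\bS\,\iota^* .
\]
We have $|\mathbf D|\ge\delta$ and $\bV_1+\bV_2=-\sigma_*\iota^*\mathbf D^{-1}\iota$. Hence, whenever $\mathbf H$ is invertible,
\begin{equation}\label{res}
\big(I-\bS(\bV_1+\bV_2)\big)^{-1}=I-\sigma_*\bS\,\iota^*\mathbf H^{-1}\iota .
\end{equation}

\emph{Step 2: monotonicity.} Let $d$ be the distance from $\theta$ to $\theta'$ in $\T$. By Proposition \ref{approx}, $X_*$ is uniformly bi-Lipschitz and $\pd_\zeta X_*$ is uniformly Lipschitz. Therefore the kernel $\sigma_*\bN(X_*-X_*')$ and its $\zeta$-derivative are bounded by $C(1+|\log d|)$, and their $\theta'$-derivatives are bounded by $C/d$. As functions of $\theta'$, they thus lie in a fixed compact subset of $L^2(\T)$.

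This has three consequences, all uniform in $\ep$ and $k_0$. First, $\|\mathbf C\|+\|\mathbf C'\|\le C$, where $\mathbf C'=\pd_\zeta\mathbf C$. Second, the norm of $\mathbf C'$ on the modes with $|k|>k_1$ tends to zero as $k_1\to\infty$. Third, $\|\mathbf C\|_{\rm HS}^2\le CL$, since $\mathscr F$ contains $O(L)$ time frequencies.

Let $v$ be a unit eigenvector of $\mathbf H$ with eigenvalue in $[-1,1]$. Then $\|\mathbf Dv\|\le C$. On the modes of $\mathscr F$ with $|k|\le\sqrt{k_0}$, we have $|\mathbf D|\ge\sqrt{k_0}-C$. So the component of $v$ on those modes has norm $O(k_0^{-1/2})$. We can therefore fix $k_0$, independently of $\ep$, so that $\|\mathbf C'v\|\le1/2$ for every such $v$. Since $\mathbf H'=I+\mathbf C'$, this gives
\begin{equation}\label{speed}
1/2\le(\mathbf H'v,v)\le3/2 .
\end{equation}

\emph{Step 3: choice of $\zeta$.} Since $\mathbf C$ is compact, the spectrum of $\mathbf H$ in $(-\delta,\delta)$ is discrete. A unit eigenvector with eigenvalue in $(-\delta/2,\delta/2)$ satisfies $\|\mathbf Cv\|\ge\delta/2$. So the number of such eigenvalues is at most
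\[
4\delta^{-2}\|\mathbf C\|^2_{\rm HS}\le n_*:=C\ep^{-14}.
\]
The discrete eigenvalues of a $C^1$ self-adjoint family form locally Lipschitz branches. At almost every point, the slope of a branch is $(\mathbf H'v,v)$ for some corresponding unit eigenvector $v$; see \cite[Chapters II and VII]{Ka}.

By \eqref{speed}, every eigenvalue in $[-\delta/4,\delta/4]$ lies on a branch that starts in $(-\delta/2,\delta/2)$ at $\zeta=0$. Each of these branches lies in $[-h,h]$ for a set of $\zeta$ of measure at most $4h$. If $h=\delta/(80n_*)$, these sets cannot cover $[0,\delta/10]$. We fix $\zeta$ outside all of them. Then $\|\mathbf H^{-1}\|\le C\ep^{-20}$, and \eqref{res} gives
\begin{equation}\label{mid}
\big\|\big(I-\bS(\bV_1+\bV_2)\big)^{-1}\big\|\le C\ep^{-21}.
\end{equation}

\emph{Step 4: the remaining gaps.} Let $K$ be the set of $a\in K_1$ that satisfy the inequalities in the first item. Then $|K_1\setminus K|\le C\ep^{30}$, so $\|\mu-\mu_1\|_{\rm TV}\le C\ep^{29}$. Replacing $\mu_1$ by $\mu$ changes $\sigma_*$ and $\bS$ by $O(\ep^{29})$, by Proposition \ref{approx} and Lemma \ref{holo}. By \eqref{block}, applied also to $|\mu-\mu_1|$, the operator $\bV_1+\bV_2$ has norm $O(\ep^{-7})$ and changes by $O(\ep^{22})$. Therefore \eqref{mid} remains true for $\mu$, which we use from now on.

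\emph{Step 5: the highest modes.} Let $|k|+|l|>L$. If $|l|>(2|a_0|+2)|k|$, then \eqref{block} is at most $C/(\ep|l|)\le C\ep$. Otherwise $|k|\ge cL$. In that case we integrate the divisor over $K$ and bound \eqref{block} by
\[
\frac{C}{\ep|k|}\log\big(\ep^{-30}|k|^3\big)\le C\ep\log(1/\ep).
\]
Thus $\bV_2$ and $\bV_3$ tend to zero in norm as $\ep\to0$.

This smallness is weaker than the loss in \eqref{mid}, so we also use the separation of frequencies. The operator $\widetilde\bS=(I-\bS\bV_2)^{-1}\bS$ is uniformly bounded. Since $\bV_2$ commutes with translations, Lemma \ref{holo} shows that $y\mapsto\tau_y\widetilde\bS\tau_{-y}$ is smooth, with uniform bounds on all derivatives. Its Fourier coefficient of index $j\in\Z^2$ shifts frequencies by $j$, and it has norm at most $C_p|j|^{-p}$ for every $p$. The frequencies of $\bV_1$ and $\bV_3$ are at least $L$ apart. Hence $\bV_1\widetilde\bS\bV_3=O(\ep^p)$ for every $p$.

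We conclude with the identity
\[
I-\bS\bV=\big(I-\bS(\bV_1+\bV_2)\big)\big(I-\widetilde\bS\bV_3\big)-\bS\bV_1\widetilde\bS\bV_3 .
\]
The first factor obeys \eqref{mid}, the second is close to the identity, and the last term is negligible.
\end{proof}

\subsection{Synthesis}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $M$ be a large integer, to be chosen below. Take $k_0$, $\zeta$, $K$, $\mu$, and $\x_*$ from Proposition \ref{wegner}. We verify the hypotheses of Proposition \ref{newton}.

\emph{Step 1: the operator $R$.} By Lemma \ref{holo} and Proposition \ref{wegner}, the operator $(I-\bS\bV)^{-1}$ is holomorphic and $O(\ep^{-21})$ on a ball of radius $c\ep^{28}$ around $\x_*$. The Diophantine condition on $K$ shows that $D^{-1}:\cC^{j+8}(K)\to\cC^j(K)$ has norm $O(\ep^{-60})$. The same bound holds with the supremum norm in $a$ in place of the Lipschitz norm.

So \eqref{BS} has a unique solution $\Phi\in\sE$, and Lemma \ref{transl} controls its angular derivatives in $\sE$. Since $H^1(J)\subset L^\infty(J)$, the angular derivatives of $\Phi$ and of $\eta^+$ are bounded. By Lemma \ref{holo}, $\bB\eta^+$ is then Lipschitz in $a$, and \eqref{tri} yields $Rf$.

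Each of these operations loses a fixed number of derivatives and a fixed power of $\ep$. Hence the first hypothesis of Proposition \ref{newton} holds for some $p_0$ and for $\Lambda=\ep^{-q_0}$, where $p_0$ and $q_0\ge2$ do not depend on $M$. Constants that depend on $M$ are absorbed by taking $\ep$ small.

\emph{Step 2: the operator $\bM$.} Let $\beta=\Pi\beta$. All angular norms of $\beta$ are comparable. So Lemmas \ref{holo} and \ref{transl} give $\|\bB\beta\|_j\le C_j\ep^{-1}\|\beta\|_0$ for every $j$. The third item of Proposition \ref{approx} provides $(Z,\dot\lambda)$, linear in $\beta$ and of size $O(\ep^{-1})\|\beta\|_0$, such that
\[
\cL(Z,\dot\lambda)=\bB\beta+f,\qquad \|f\|_{p_0}\le C\ep^{M-1}\|\beta\|_0 .
\]
By \eqref{M2}, the map $\beta\mapsto(\beta+\Pi\eta,\dot\lambda)$ is a right inverse of $\bM$ up to an error of norm $O(\ep^{M-1-q_0})$. If $M>q_0+1$, a Neumann series gives an exact right inverse of norm $O(\ep^{-1})$.

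\emph{Step 3: an exact solution.} Truncate the Fourier series of $X_*$ at frequency $1/\ep$. In each $\cC^j$, this changes $X_*$ by less than any power of $\ep$. So the preceding conclusions persist after we increase $q_0$ by one. The truncation is uniformly bounded in each norm $\|\cdot\|_{j,\ep}$.

Take $\varrho=\Lambda^{-2}$. Then the third hypothesis of Proposition \ref{newton} holds, even with $2\varrho$ in place of $\varrho$. By Lemma \ref{transl}, $\|E(\x_*)\|_{0,2\varrho}\le\Lambda$. The three lines theorem gives
\[
\|E(\x_*)\|_{0,\varrho}\le C(\Lambda\ep^M)^{1/2}.
\]
Now choose $M$ large in terms of $p$, $p_0$, and $q_0$, and then take $\ep$ small. Proposition \ref{newton} and Cauchy's estimates give a symmetric $(X,\sigma_\ep,\Omega_\ep)$ that is analytic in $(\theta,t)$, lies within $\ep$ of $\x_*$ in $\cC^{p+1}(J)$, and satisfies
\begin{equation}\label{inv}
\pd_tX+(a+\zeta)X_\theta=u\circ X\quad\text{for all }a\in K .
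\end{equation}

\emph{Step 4: the vorticity.} Let $\omega_\ep=\sigma_\ep\int\mathbf 1_{\cD_a}d\mu(a)$. This function is constant on each side of the layer. Inside the layer, $\omega_\ep\circ X$ is a monotone function of $a$ alone. Its derivative is at most $2\sigma_\ep/\ep$ in modulus and vanishes off $K$. The map $(a,\theta,t)\mapsto(X,t)$ is uniformly bi-Lipschitz, so $\omega_\ep$ is Lipschitz with constant $C/\ep$.

At points with label outside $K$, $\omega_\ep$ is locally constant in space and time. At almost every point with label in $K$, the chain rule and \eqref{inv} give
\[
(\pd_t\omega_\ep+u\cdot\nabla\omega_\ep)\circ X=D(\omega_\ep\circ X)=0 .
\]
So $\omega_\ep$ is a classical periodic solution. The four items of the theorem follow from \eqref{inv}, the first item of Proposition \ref{approx}, and the symmetry of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Propositions \ref{puls} and \ref{twist} provide the admissible tuples. By \eqref{exp} and \eqref{mode}, the diameters of $\cD(0)$ and $\cD(\pi)$ are
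\[
2(1+\kappa)\pm\frac{2sA_n^-}{1-\kappa}+O(s^2).
\]
These differ for small $s$, since $A_n^+A_n^-\to1$. Apply Theorem \ref{thm1} to each patch, with $\ep$ so small that the supports of $\omega_\ep(0)$ and $\omega_\ep(\pi)$ also have different diameters. The resulting solutions are not rigid motions, and they converge to the ellipse.
\end{proof}

\appendix
\section{Tools from analysis}\label{app}

\subsection{Regularity from translation invariance}

\begin{lem}[Angular regularity]\label{transl}
Let $F$ be holomorphic and bounded by $\Lambda_1$ on a ball of radius $1/\Lambda_2\le1$ in $\cC^p$. Suppose that $F$ takes values in a Banach space of functions on which translations act isometrically, and that $F$ commutes with small translations. Let $\x$ lie in the concentric ball of half the radius.
\begin{enumerate}
\item If $\x\in\cC^{p+j}$, then the angular derivatives of $F(\x)$ of order $j$ are holomorphic in $\x$. Their norms are at most $C_j\Lambda_1\Lambda_2^j(1+\|\x\|_{p+j})^j$.
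\item Suppose that $\x$ is analytic and that $\tau_y\x$ stays in the ball for complex $|y|\le\varrho$. Then $F(\x)$ is analytic on the strip of width $\varrho$, and its translate by $iy$ is $F(\tau_{iy}\x)$.
\end{enumerate}
\end{lem}

\begin{proof}
For small real $y$ we have $\tau_yF(\x)=F(\tau_y\x)$. In the first case, the right side is $C^j$ in $y$, and the chain rule and Cauchy's estimates bound its derivatives. In the second case, the right side is holomorphic in $y$ and provides the extension.
\end{proof}

The same proof covers additional linear arguments. Lemma \ref{transl} and the Sobolev embedding on $\T^2$ convert $L^2$ bounds in the angles into uniform bounds, at the cost of finitely many derivatives.

\subsection{One-sided smoothness of the velocity of a patch}

\begin{lem}[Dependence on the two curves]\label{oneside}
Let $Y_0$ be a smooth embedded curve, and let $p\in\N$. There are $p'$ and two $C^p$ maps $\mathbf u^{\rm in}$ and $\mathbf u^{\rm out}$, from a neighborhood of $(Y_0,Y_0)$ in $C^{p'}(\T)^2$ to $C^p(\T)$, with the following property. The function $\mathbf u[Y']\circ Y$ equals $\mathbf u^{\rm in}(Y',Y)$ if $Y$ lies in the closed interior of $Y'$, and it equals $\mathbf u^{\rm out}(Y',Y)$ if $Y$ lies in the closed exterior.
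\end{lem}

\begin{proof}
Each component of $\mathbf u[Y']$ is a single layer potential of total mass zero. So it is the unique continuous decaying function that is harmonic off $Y'$ and has a given jump in its normal derivative. Choose a diffeomorphism $\Theta$ with $\Theta\circ Y_0=Y'$ that is affine in $Y'$ and equals the identity outside a compact set. Composition with $\Theta$ gives a transmission problem on fixed domains, whose coefficients and data are analytic in $Y'$.

By Schauder theory and a Neumann series, $\mathbf u[Y']\circ\Theta$ is analytic in $Y'$, with values in $C^{p'-2}$ of a closed collar on either side of $Y_0$. Extend each of these two restrictions across $Y_0$ by a linear extension operator, and compose with $\Theta^{-1}\circ Y$. The resulting maps are $C^p$ if $p'$ is large.
\end{proof}

Time-dependent curves are handled by applying the lemma on finitely many short time intervals and using the chain rule.

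\subsection{Newton's method}

\begin{proof}[Proof of Proposition \ref{newton}]
Put $\Gamma=\Lambda/\varrho$ and $\varrho_j=(1+2^{-j})\varrho/2$. Below, $c_1$ and $c_2$ are exponents that depend only on $p$. Let $G$ be the given right inverse of $\bM$ at $\x_*$. By Cauchy's estimate, there is $c_1\ge3$ such that $\|\bM_\x G-I\|\le1/2$ for every real symmetric $\x$ with $\|\x-\x_*\|_p\le\Gamma^{-c_1}$. For such $\x$, the operator $G(\bM_\x G)^{-1}$ is a right inverse of $\bM_\x$.

Start from $\x_0=\x_*$. Suppose that $\x_j$ is real and symmetric, and that $\|\x_j-\x_*\|_{p,\varrho_j}\le\Gamma^{-c_1}$. Let $e_j=\|E(\x_j)\|_{0,\varrho_j}$. By \eqref{M1}, there is a real symmetric $\mathbf z_j$ with $\cL\mathbf z_j=-E(\x_j)$ on $K$. The auxiliary pair $(\beta,\dot\lambda)$ has frequencies at most $\Lambda\le1/\varrho$, so its norms on the strip are controlled by those on the real torus. Lemma \ref{transl} and two applications of Cauchy's estimates give
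\[
\|\mathbf z_j\|_{p,\varrho_{j+1}}\le(2^j\Gamma)^{c_2}e_j .
\]
Set $\x_{j+1}=\x_j+\mathbf z_j$. By \eqref{dE}, the new error is the sum of a second-order Taylor remainder and a term bilinear in $\pd_\theta E(\x_j)$ and $\mathbf z_j$. This identity extends to the strip by analyticity. After increasing $c_2$, we get
\[
e_{j+1}\le(2^j\Gamma)^{c_2}e_j^2 .
\]
Thus $d_j=(2^{j+1}\Gamma)^{c_2}e_j$ satisfies $d_{j+1}\le d_j^2$. If $q$ is large, then $d_0\le\Gamma^{-c_1}/2$. The corrections then sum to at most $2d_0$, the induction continues, and $\x_j$ converges to a zero with the stated bound.

If the data depend continuously on parameters, then so does each iterate, and the convergence is uniform.
\end{proof}

\end{document}
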